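\documentclass[11pt,reqno]{amsproc}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\RR{\mathbb R}
\def\TT{\mathbb T}
\def\GG{\mathcal G}
\def\eps{\varepsilon}
\def\erf{\mathrm{Erf}}
\DeclareMathOperator{\dist}{dist}

\title[Prandtl blowup for the impulsively started cylinder]{Finite time blowup in the Prandtl equations for the impulsively started cylinder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Van Dommelen and Shen found numerically that the Prandtl boundary layer on an impulsively started cylinder breaks down in finite time. The known blowup theorems concern a different singularity, which forms on a symmetry axis from large data. We prove that the solution of the original problem cannot remain smooth for all time. More generally, for every nonzero steady periodic analytic outer flow with a stagnation point, we prove blowup whenever there is one vertical line on which the outer flow is nonzero and the initial back flow is no faster than it. No symmetry or largeness is assumed.
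\end{abstract}

\maketitle

\section{Introduction}

Let $U=U(x)$ be the trace on the wall of a steady Euler flow. The associated Prandtl system on $\TT\times\RR_+$, where $\TT=\RR/2\pi\mathbb Z$ and $\RR_+=[0,\infty)$, reads
\begin{align}
&\partial_t u-\partial_{yy}u+u\partial_xu+v\partial_yu=UU', \label{eq:P1}\\
&\partial_xu+\partial_yv=0, \label{eq:P2}\\
&u|_{y=0}=v|_{y=0}=0,\qquad u|_{y\to\infty}=U. \label{eq:P3}
\end{align}
We assume throughout that
\begin{equation}
U\in C^\infty(\TT)\ \text{has at least one zero, and all its zeros are of finite order.}
\label{eq:U}
\end{equation}
The main example is the flow past a circular cylinder, $U=\kappa\sin x$ with $\kappa\ne0$.

Let $I$ be $[0,T)$ or $(0,T)$. We call $u$ a \emph{classical solution on $I$} if $u$, $\partial_xu$, $\partial_yu$ are continuous on $I\times\TT\times\RR_+$, if $u$ is of class $C^3$ and solves \eqref{eq:P1}--\eqref{eq:P3} on $(0,T)\times\TT\times\RR_+$, and if
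\begin{equation}
|u-U|+|\partial_xu-U'|+|\partial_yu|\to0\quad\text{as }y\to\infty,
\label{eq:match}
\end{equation}
uniformly for $x\in\TT$ and $t$ in compact subsets of $I$. No rate is required in \eqref{eq:match}. By finite time blowup we mean that a solution has no classical continuation to all positive times. Our aim is to prove blowup for the problem computed by van Dommelen and Shen, and for general data.

\begin{remark}[\bf The numerical prediction and the earlier theorems]
In \cite{VDS80} the cylinder is started impulsively: $U=\kappa\sin x$ and $u|_{t=0}=U$ for $y>0$. The computed solution becomes singular at $t\approx3/|\kappa|$, about $111^\circ$ from the front stagnation point; see also \cite{GSS09}.

The first blowup theorem is due to E and Engquist \cite{EE97}, for $U=0$. Kukavica, Vicol, and Wang \cite{KVW17} treated $U=\kappa\sin x$, with odd data such as
\begin{equation}
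u_0=\bigl(\kappa\,\erf(y/2)-Ay^2e^{-y^2}\bigr)\sin x,\qquad A\ \text{large}.
\label{eq:KVW}
\end{equation}
Collot, Ghoul, Ibrahim, and Masmoudi \cite{CGIM22} then gave a precise description of this type of singularity, including its stability in the odd class. All three papers rest on the closed equation for $\partial_xu$ on a symmetry axis. For the impulsive start this trace stays bounded, see \eqref{eq:bounds} below, so that equation does not detect the breakdown. Singularities without symmetry were constructed for the inviscid system in \cite{CGM21}. For the viscous system, the onset of back flow under an adverse pressure gradient was proved in \cite{WZ20}. To our knowledge, blowup for the impulsive start has remained open.
\end{remark}

For the impulsive start, the local solution is the sum of $U\erf(y/\sqrt{4t})$ and a regular part that vanishes at $t=0$; see \cite{CLS13}. All we use about the initial time is that
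\begin{equation}
\lim_{t\to0^+}\ \sup_{x,y}\ \dist\bigl(u(t,x,y),\{\rho\,U(x):0\le\rho\le1\}\bigr)=0.
\label{eq:start}
\end{equation}
This also holds for every classical solution on $[0,T)$ whose datum lies between $0$ and $U$, for instance \eqref{eq:KVW} with $A=0$.

\begin{theorem}[\bf Blowup for the impulsively started cylinder]
\label{thm:VDS}
There is a universal constant $C_*$ with the following property. Let $U=\kappa\sin x$ with $\kappa\neq0$, and let $u$ be a classical solution on $(0,T)$ which obeys \eqref{eq:start}. Then
\[
T\le C_*/|\kappa|.
\]
Moreover, for $0<t<T$ we have
\begin{equation}
|u|\le|U|,\qquad |\partial_yu|\le C_*|\kappa|\bigl(|\kappa|^{1/2}+t^{-1/2}\bigr),\qquad |\partial_xu|\le|\kappa|\ \text{ for }x\in\{0,\pi\}.
\label{eq:bounds}
\end{equation}
\end{theorem}

\begin{theorem}[\bf Blowup for general data and outer flows]
\label{thm:main}
Let $U$ obey \eqref{eq:U}, and let $u$ be a classical solution on $[0,T)$ with datum $u_0$. Assume that at a single point $x_*\in\TT$ one of the following holds:
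\begin{itemize}
\item[(a)] $U(x_*)\neq0$, and $u_0(x_*,y)/U(x_*)\ge-1$ for all $y\ge0$;
\item[(b)] $U(x_*)=0$, $U'(x_*)<0$, and $u_0(x_*,y)=0$ for all $y\ge0$.
\end{itemize}
Then $T<\infty$.
\end{theorem}

\begin{remark}[\bf The class of initial data]
For $U=\kappa\sin x$, condition (b) holds for \emph{every} odd datum. Thus the conclusion of \cite{KVW17} is true without the size and sign conditions imposed there. Condition (a) involves no symmetry, and its strict form is open in $L^\infty$. Local solutions exist for suitably decaying data that are analytic in $x$ \cite{SC98,LCS03,KV13}. Our proofs use neither analyticity nor uniqueness.
\end{remark}

\begin{remark}[\bf The role of the outer flow]
If $U$ is constant, shear flows are global solutions, and for $U=0$ there are global solutions for small analytic data \cite{PZ21}. By Theorem~\ref{thm:main}, small data global existence fails for $U=\kappa\sin x$, however small $\kappa\ne0$ is.
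\end{remark}

\begin{remark}[\bf What is not proved]
As in \cite{EE97,KVW17}, the argument is by contradiction. It does not locate the first singularity, give its profile, or decide which norm diverges first. The constant $C_*$ is not meant to be sharp. We leave open outer flows without zeros, and data for which (a) and (b) fail at every $x_*$.
\end{remark}

\begin{remark}[\bf The mechanism]
On a vertical line that moves like an inviscid particle, the relative velocity of the fluid solves a linear parabolic equation. It follows that in a smooth solution there is eventually a fixed line which no fluid crosses in the upstream direction. On the other hand, the layer thickens near the rear stagnation point, and the rate at which fluid turns around there becomes arbitrarily large. Viscosity can stop the returning fluid only at a bounded rate, so that some of it must cross the line.

Inviscid particle paths are central in \cite{VDS80,CGM21}. The thickening was found by formal asymptotics in \cite{PJ62,VDS85}. We quantify it using the profile $z\sqrt{\log(1/z)}$, familiar from Oleinik's estimates in Crocco variables \cite{OS99}, but without assuming monotonicity. We count zeros by the classical Sturm argument, in the form of \cite{Nickel62,Matano82}. The use of a weighted Lyapunov functional follows \cite{KVW17}, although here the weight is a function on the phase plane.
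\end{remark}

Section~\ref{sec:proof} contains the proofs of both theorems, except for two lemmas. The first, on the vorticity, is proved in Section~\ref{sec:omega}. The second provides the weight, which is built in Section~\ref{sec:w}.

\section{Proof of Theorems~\ref{thm:VDS} and~\ref{thm:main}}
\label{sec:proof}

\subsection{Normalization and a quantitative statement}
The system is invariant under translations in $x$, under the reflection
\begin{equation}
(u,U)\mapsto\bigl(-u(t,-x,y),\,-U(-x)\bigr),
\label{eq:reflect}
\end{equation}
and, for $a>0$, under the scaling
\begin{equation}
(u,U)\mapsto\bigl(a^{-1}u(t/a,x,y/\sqrt a),\,a^{-1}U\bigr).
\label{eq:scale}
\end{equation}
We may therefore assume from now on that $|U|,|U'|\le1/10$. We write
\[
\omega=\partial_yu,\qquad L=\partial_t+u\partial_x+v\partial_y-\partial_{yy},\qquad V_\eps=\sqrt{U^2+\eps^2}.
\]
Note that $V_\eps V_\eps'=UU'$, and that \eqref{eq:P1}--\eqref{eq:P3} give
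\begin{equation}
Lu=UU',\qquad L\omega=0,\qquad \partial_y\omega|_{y=0}=-UU'.
\label{eq:omega}
\end{equation}
Both theorems are consequences of the next statement.

\begin{proposition}
\label{prop:main}
Let $U(x_*)>0$ and $0\le\theta<1$. There exist $\eps_*>0$ and $T_*<\infty$, depending only on $U,x_*,\theta$, with the following property. Let $u$ be a classical solution on $[0,T)$ such that
\begin{equation}
u(0,x_*,y)\ge-\theta U(x_*)\quad\text{for all }y\ge0,
\label{eq:H1}
\end{equation}
and such that, for some $\bar t\in[0,T)$ and $\bar x\in\TT$,
\begin{equation}
|u(\bar t,\bar x,y)|\le V_{\eps_*}(\bar x)\quad\text{for all }y\ge0.
\label{eq:H2}
\end{equation}
Then $T\le\bar t+T_*$.
\end{proposition}

In the proof, $C$ denotes positive constants that depend only on $U,x_*,\theta$. Any further dependence is indicated. No constant depends on the solution.

\subsection{Restriction of the dynamics to a moving vertical line}
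Let $[t_0,t']\subset[0,T)$ and $\gamma\in C^2([t_0,t'])$, and set
\[
q(t,y)=u(t,\gamma(t),y)-\dot\gamma(t).
\]
Since $\partial_tq=\partial_tu+\dot\gamma\,\partial_xu-\ddot\gamma$, equation \eqref{eq:P1} becomes
\begin{equation}
\partial_tq-\partial_{yy}q+v\,\partial_yq+(\partial_xu)\,q=(UU')(\gamma)-\ddot\gamma,
\label{eq:q}
\end{equation}
with the coefficients evaluated at $x=\gamma(t)$. The boundary values are $q=-\dot\gamma$ at $y=0$ and $q\to U(\gamma)-\dot\gamma$ as $y\to\infty$.

We call $\gamma$ an \emph{inviscid path} if $\ddot\gamma=(UU')(\gamma)$. The function
\[
E(x,c)=U(x)^2-c^2
\]
is constant along $(x,c)=(\gamma,\dot\gamma)$ for such a path. Solutions of $\dot\gamma=\pm V_\eps(\gamma)$ and of $\dot\gamma=-U(\gamma)$ are inviscid paths.

\subsection{Minimum principle}
The parabolic boundary of $R=[t_0,t']\times[0,Y]$ consists of the sides $t=t_0$, $y=0$, and $y=Y$.

\begin{lemma}
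\label{lem:min}
Assume that $\ddot\gamma\le(UU')(\gamma)$ on $[t_0,t']$.
\begin{itemize}
\item[(i)] Every connected component of $R\cap\{q<0\}$ meets the parabolic boundary of $R$.
\item[(ii)] If $q(t_0,\cdot)\ge0$, and if $\dot\gamma\le0$ and $\dot\gamma<U(\gamma)$ on $[t_0,t']$, then $q\ge0$ on $[t_0,t']\times\RR_+$.
\end{itemize}
The lemma remains true when all its inequalities are reversed.
\end{lemma}

\begin{proof}
Let $p=e^{-Mt}q$ with $M>\max_R|\partial_xu|$. On the closure of a component, $p$ has a negative minimum, which is attained in the component itself. If this point is not on the parabolic boundary, then $\partial_tp\le0$, $\partial_yp=0$, $\partial_{yy}p\ge0$, and $(M+\partial_xu)p<0$ there. This contradicts \eqref{eq:q}, and (i) follows. In (ii), by \eqref{eq:match}, we have $q\ge0$ on the parabolic boundary for all large $Y$, so (i) applies. For the last claim, replace $q$ by $-q$.
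\end{proof}

As a first application, a bound on one vertical line spreads to the whole domain.

\begin{lemma}
\label{lem:sweep}
For every $\eps>0$ there is $T_\eps<\infty$ such that, if $|u(\bar t,\bar x,\cdot)|\le V_{\eps/4}(\bar x)$, then $|u|\le V_{\eps/2}$ on $\TT\times\RR_+$ for $\bar t+T_\eps\le t<T$.
\end{lemma}

\begin{proof}
For $\sigma\in[\eps/4,\eps/2]$, solve $\dot\gamma_\sigma=-V_\sigma(\gamma_\sigma)$ on $\RR$ with $\gamma_\sigma(\bar t)=\bar x$. By Lemma~\ref{lem:min}(ii), we have $u\ge-V_\sigma\ge-V_{\eps/2}$ on the line $x=\gamma_\sigma(t)$ for $t\ge\bar t$. The time $\int_\TT dx/V_\sigma$ needed for one revolution is strictly decreasing in $\sigma$. Hence there is $T_\eps$, independent of $\bar x$, such that $|\gamma_{\eps/2}(t)-\gamma_{\eps/4}(t)|\ge2\pi$ for $t\ge\bar t+T_\eps$. By continuity in $\sigma$, the points $\gamma_\sigma(t)$ then cover $\TT$. The upper bound follows in the same way from the paths $\dot\gamma=V_\sigma(\gamma)$.
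\end{proof}

\subsection{A barrier for the reversed flow}
After a translation, the component of $\{U>0\}$ containing $x_*$ is $(0,\ell)$. By \eqref{eq:U} there is $d>0$ such that $U'>0$ on $(0,d]$, $U'<0$ on $[\ell-d,\ell)$, and $x_*\in[d,\ell-d]$. Fix
\[
0<e_*<(1-\theta^2)\min_{[d,\ell-d]}U^2 .
\]
For $0<e\le e_*$, the set $\{x\in(0,\ell):U^2\ge e\}$ is an interval $[x_-(e),x_+(e)]$, with $U'(x_-(e))>0>U'(x_+(e))$. Therefore
\[
\Gamma_e=\{(x,c)\in(0,\ell)\times\RR:E(x,c)=e\}
\]
is the orbit of a periodic inviscid path. Its period $\Pi(e)$ is continuous on $(0,e_*]$. We set $x_0=x_-(e_*)$ and $x_1=x_+(e_*)$, so that
\begin{equation}
U^2\ge e_*\ \text{ on }[x_0,x_1],\qquad U'<0\ \text{ on }[x_1,\ell).
\label{eq:x01}
\end{equation}

\begin{lemma}
\label{lem:barrier}
Assume \eqref{eq:H1}, and let $0<e\le e_*$.
\begin{itemize}
\item[(i)] If $\Pi(e)\le t<T$, then $u(t,x_-(e),\cdot)\ge0$.
\item[(ii)] If $2\Pi(e)\le t<T$, if $(x,c)\in\Gamma_e$, and if $c\ne0$ is a regular value of $u(t,x,\cdot)$, then the equation $u(t,x,y)=c$ has at most two solutions $y$.
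\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $\gamma$ be the inviscid path with $\gamma(0)=x_*$ and
\[
\dot\gamma(0)=-\sqrt{U(x_*)^2-e}\le-\theta U(x_*).
\]
It first reaches $x_-(e)$, with zero velocity, at a time $s\le\Pi(e)/2$. Until then $\dot\gamma\le0<U(\gamma)$, so Lemma~\ref{lem:min}(ii) gives $u(s,x_-(e),\cdot)\ge0$. From time $s$ on, apply the same lemma to the constant path $x_-(e)$. This is allowed because $UU'>0$ at that point.

(ii) Let $\gamma$ be the inviscid path with $(\gamma(t),\dot\gamma(t))=(x,c)$. Choose $s\in[t-\Pi(e),t)$ with $\gamma(s)=x_-(e)$. Since $\dot\gamma<U(\gamma)$, there is $Y$ such that $q>0$ on $[s,t]\times[Y,\infty)$. Let $R=[s,t]\times[0,Y]$. By (i) we have $q(s,\cdot)\ge0$. On the wall, $q=-\dot\gamma$ is negative exactly at the times in $(s,s+\Pi(e)/2)$. Thus the part of the parabolic boundary on which $q<0$ is connected. By Lemma~\ref{lem:min}(i), the set $R\cap\{q<0\}$ is connected as well.

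The zeros of $q(t,\cdot)$ are simple and lie in $(0,Y)$. If there are three or more, we find $0<y_1<y_2<y_3<Y$ with $q(t,y_1)<0$, $q(t,y_2)>0$, and $q(t,y_3)<0$. Join $(t,y_1)$ to $(t,y_3)$ by a path in $R\cap\{q<0\}$. By the reversed form of Lemma~\ref{lem:min}(i), a path in $R\cap\{q>0\}$ joins $(t,y_2)$ to the parabolic boundary. The endpoints of the two paths alternate on $\partial R$. Hence the paths meet, which is impossible.
\end{proof}

\subsection{A Lyapunov functional}
Let $0<\delta<\sqrt{e_*}/20$ be a parameter, which is fixed in Section~\ref{sec:end}. We set
\[
x_\delta=x_+(\delta^2),\qquad J_\delta=[x_+(e_*/10),\,x_+(16\delta^2)]\subset[x_1,x_\delta],\qquad \Lambda(x)=\sqrt{\log\frac1{U(x)}} .
\]
We have $\Lambda\ge1$, and $\int_0^\ell\Lambda\,dx<\infty$ by \eqref{eq:U}. We stress that the constants $C$ below are independent of $\delta$.

\subsubsection{Properties of the vorticity}
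The thickening of the layer near $x=\ell$ is expressed by the additional factor of $U$ in the one-sided bound \eqref{eq:om2}.

\begin{lemma}
\label{lem:omega}
There exist $\eps=\eps(\delta)\in(0,\delta]$ and $S_\delta<\infty$ with the following property. If $|u|\le V_{\eps/2}$ for $t_0\le t<T$, then
\begin{equation}
|\omega|\le1+(t-t_0)^{-1/2}\quad\text{for }t_0<t<T,
\label{eq:om0}
\end{equation}
and for $t_0+S_\delta\le t<T$ and $y\ge0$ we have
\begin{align}
|\omega|&\le CU\Lambda\quad\text{ for }x\in[x_0,x_\delta], \label{eq:om1}\\
\omega&\le CU^2\Lambda\quad\text{for }x\in[x_1,x_\delta]. \label{eq:om2}
\end{align}
\end{lemma}

\subsubsection{Properties of the weight function}
The derivative along inviscid paths of a function of $(s,x,c)$ is
\[
D=\partial_s+c\,\partial_x+UU'\partial_c .
\]

\begin{lemma}
\label{lem:w}
There exist $\tau=\tau(\delta)>0$ and a smooth function $w=w(s,x,c)\ge0$ on $\RR_+\times[x_0,\ell)\times\RR$ with the following properties.
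\begin{itemize}
\item[(w1)] $w=0$ if $s\ge4\tau$, or $x\ge x_\delta$, or $c\ge U(x)/2$. Also, $w(s,x_0,c)=0$ for $c\ge0$.
\item[(w2)] $Dw\ge0$ everywhere.
\item[(w3)] For $s\le\tau$ and $x\in J_\delta$ we have $w(s,x,0)=1$, $\partial_cw\le0$, and $Dw\ge\frac34U|U'|\,|\partial_cw|$.
\item[(w4)] $U|\partial_cw|+U^2|\partial_{cc}w|\le C$, and the left side vanishes unless $\delta^2/5\le E(x,c)\le e_*$.
\end{itemize}
\end{lemma}

Lemmas~\ref{lem:omega} and~\ref{lem:w} are proved in Sections~\ref{sec:omega} and~\ref{sec:w}.

\subsubsection{Evolution of the functional}
With $\eps=\eps(\delta)$, define
\[
\eps_*=\frac\eps4,\qquad T_1=T_\eps+S_\delta+2\max_{\delta^2/5\le e\le e_*}\Pi(e),\qquad T_*=T_1+4\tau.
\]
Assume \eqref{eq:H1}--\eqref{eq:H2}, and suppose that $T>\bar t+T_*$. Let $t_1=\bar t+T_1$. By Lemma~\ref{lem:sweep}, the bounds \eqref{eq:om1}--\eqref{eq:om2} hold for $t\in[t_1,t_1+4\tau]$. Both parts of Lemma~\ref{lem:barrier} also apply at these times, for all $e\in[\delta^2/5,e_*]$. For such $t$ we set
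\[
\GG(t)=\int_{x_0}^{x_\delta}\!\!\int_0^\infty F\,dy\,dx\ \ge0,\qquad F(t,x,y)=w\bigl(t-t_1,x,u(t,x,y)\bigr).
\]
This is a weighted area of the fluid that is turning around or moving upstream. By (w1), the function $F$ vanishes at $x=x_\delta$. It vanishes for large $y$ by \eqref{eq:match}, and at $x=x_0$ by Lemma~\ref{lem:barrier}(i). The chain rule and \eqref{eq:omega} give
\[
\partial_tF+\partial_x(uF)+\partial_y(vF)-\partial_{yy}F=LF=Dw-\omega^2\partial_{cc}w,
\]
where the derivatives of $w$ are evaluated at $(t-t_1,x,u)$. Integrating, we obtain
\begin{align}
\frac{d\GG}{dt}&=\int_{x_0}^{x_\delta}\!\!\int_0^\infty Dw\,dy\,dx-\int_{x_0}^{x_\delta}\!\!\int_0^\infty\omega^2\partial_{cc}w\,dy\,dx-\int_{x_0}^{x_\delta}(\omega\,\partial_cw)|_{y=0}\,dx\notag\\
&=I_1-I_2-I_3.
\label{eq:dG}
\end{align}

\subsubsection{Bound for $I_1$}
By (w2) we always have $I_1\ge0$. Now let $t\le t_1+\tau$ and $x\in J_\delta$. Then $F=1$ at $y=0$ and $F=0$ for large $y$. Using (w3) and \eqref{eq:om2}, we get
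\[
1=-\int_0^\infty\partial_yF\,dy=\int_0^\infty|\partial_cw|\,\omega\,dy\le CU^2\Lambda\int_0^\infty|\partial_cw|\,dy .
\]
On $J_\delta$ we have $|U'|/(U\Lambda)=2\Lambda'$. Hence (w2) and (w3) yield
\begin{equation}
I_1\ge\frac1C\int_{J_\delta}\frac{|U'|}{U\Lambda}\,dx\ge\frac1C\sqrt{\log\frac1{4\delta}}-C\qquad\text{for }t_1\le t\le t_1+\tau.
\label{eq:I1}
\end{equation}

\subsubsection{Bounds for $I_2$ and $I_3$}
Fix $t$ and $x$, and let $B=\{c:\delta^2/5\le E(x,c)\le e_*\}$, a subset of $[-U(x),U(x)]$. By Sard's theorem and Lemma~\ref{lem:barrier}(ii), the function $u(t,x,\cdot)$ takes almost every value in $B$ at most twice. The area formula then gives
\[
\int_0^\infty\mathbf 1_B(u)\,|\omega|\,dy\le2|B|\le4U .
\]
Together with (w4) and \eqref{eq:om1}, this implies
\[
\int_0^\infty\omega^2|\partial_{cc}w|\,dy\le\frac C{U^2}\cdot U\Lambda\cdot4U\le C\Lambda .
\]
Also $|\omega\,\partial_cw|\le C\Lambda$, again by (w4) and \eqref{eq:om1}. Therefore
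\begin{equation}
|I_2|+|I_3|\le C\int_0^\ell\Lambda\,dx\le C\qquad\text{for }t_1\le t\le t_1+4\tau.
\label{eq:I23}
\end{equation}

\subsubsection{Proof of Proposition~\ref{prop:main}}
\label{sec:end}
We integrate \eqref{eq:dG} over $[t_1,t_1+4\tau]$, and use \eqref{eq:I1}, \eqref{eq:I23}, $I_1\ge0$, and $\GG(t_1)\ge0$. This gives
\[
\GG(t_1+4\tau)\ge\tau\Bigl(\frac1{C_0}\sqrt{\log\frac1{4\delta}}-C_0\Bigr)
\]
with $C_0=C_0(U,x_*,\theta)$. Fix $\delta$, in terms of $C_0$ and $e_*$, so small that the right side is positive. Since $\GG(t_1+4\tau)=0$ by (w1), we have a contradiction. Thus $T\le\bar t+T_*$. \qed

\subsection{Conclusion of the proof of Theorem~\ref{thm:VDS}}
By \eqref{eq:scale} with $a=10|\kappa|$, and a translation by $\pi$ if $\kappa<0$, it suffices to treat $\kappa=1/10$. Take $x_*=\bar x=\pi/2$ and $\theta=1/2$. By \eqref{eq:start}, for every small $t_0>0$ the solution $u(t_0+\cdot)$ obeys \eqref{eq:H1} and \eqref{eq:H2} with $\bar t=0$. Hence $T\le t_0+T_*$, and so $T\le T_*$.

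Next let $\sigma>0$. By \eqref{eq:start} we have $|u(t_0)|\le V_\sigma$ everywhere for all small $t_0$. Lemma~\ref{lem:min}(ii), applied to all the paths $\dot\gamma=\pm V_\sigma(\gamma)$, propagates this bound to later times. Letting $\sigma\to0$ gives $|u|\le|U|$, and this implies $|\partial_xu|\le|U'|$ at the zeros of $U$. The bound on $\partial_yu$ is \eqref{eq:om0} with $t_0\to0$. Undoing the scaling gives \eqref{eq:bounds}. \qed

\subsection{Conclusion of the proof of Theorem~\ref{thm:main}}
Suppose that $T=\infty$. We show that the hypotheses of Proposition~\ref{prop:main} hold after a shift in time, which is a contradiction.

\subsubsection{Condition \eqref{eq:H2} holds for every global solution}
Let $\eps_*>0$ be given. By \eqref{eq:omega} we have $L(u^2-U^2)=-2\omega^2\le0$. The function $g=(u^2-U^2-\eps_*^2/2)_+$ vanishes near the wall and for large $y$, locally uniformly in time. Multiplying by $g$ and integrating over $\TT\times\RR_+$, we find
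\begin{equation}
\frac d{dt}\|g\|_{L^2}^2\le-2\|\partial_yg\|_{L^2}^2 .
\label{eq:energy}
\end{equation}
Since $\sup_yg^2\le2\int_0^\infty|g\,\partial_yg|\,dy$, it follows that
\begin{equation}
\frac d{dt}\|g\|_{L^2}^4\le-4\|g\|_{L^2}^2\|\partial_yg\|_{L^2}^2\le-\Bigl(\int_\TT\sup_yg^2\,dx\Bigr)^2 .
\label{eq:nash}
\end{equation}
As $\|g\|_{L^2}^4\ge0$, we cannot have $\sup_yg\ge\eps_*^2/2$ for all $t>0$ and all $x$. This proves \eqref{eq:H2} for some $(\bar t,\bar x)$. It remains to find a time at which \eqref{eq:H1} holds, for some $x_*$ and some $\theta<1$.

\subsubsection{Condition \eqref{eq:H1} in case \rm(a)}
By \eqref{eq:reflect} we may assume $U(x_*)>0$. Let $\dot\gamma=-U(\gamma)$ with $\gamma(0)=x_*$, so that $U(\gamma)>0$ at all times. Lemma~\ref{lem:min}(ii) gives $q\ge0$. Since $q=U(\gamma)>0$ on the wall, the strong maximum principle for \eqref{eq:q} shows that $q(1,\cdot)>0$. Moreover $q(1,y)\to2U(\gamma(1))$ as $y\to\infty$, so $\inf_yq(1,y)>0$. This is \eqref{eq:H1} at time $1$ and at the point $\gamma(1)$.

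\subsubsection{Reduction of case {\rm(b)} to case \rm(a)}
The constant path $\gamma=x_*$ is inviscid. The corresponding $q=u(t,x_*,y)$ vanishes at $t=0$, at $y=0$, and as $y\to\infty$. Since $\partial_xu$ is bounded on bounded time intervals, the maximum principle for \eqref{eq:q} gives $u(t,x_*,y)=0$ for all $t,y$.

Let $k=-U'(x_*)>0$ and $f(t,y)=-k^{-1}\partial_xu(t,x_*,y)$. Differentiating \eqref{eq:P1} in $x$ at $x=x_*$, as in \cite{EE97,KVW17}, we get
\[
\partial_tf+v\partial_yf-\partial_{yy}f=k(f^2-1),\qquad\partial_yv=kf,\qquad f|_{y=0}=0,\qquad f|_{y\to\infty}=1 .
\]
Thus $r=e^{2kt}(1+f)$ obeys
\[
\partial_tr+v\partial_yr-\partial_{yy}r=ke^{-2kt}r^2\ge0 .
\]
For $t>0$, the function $g=(1-r)_+$ vanishes near the wall and for large $y$, and $f\le0$ on its support. Hence
\[
\frac d{dt}\int_0^\infty g^2\,dy\le k\int_0^\infty fg^2\,dy-2\int_0^\infty(\partial_yg)^2\,dy\le-2\int_0^\infty(\partial_yg)^2\,dy ,
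\]
which is \eqref{eq:energy} on $\RR_+$. As in \eqref{eq:nash}, we deduce that $\frac d{dt}\|g\|_{L^2}^4\le-\sup_yg^4$. So there is $t_0>0$ with $\sup_yg(t_0,y)<1$, and then $\inf_yf(t_0,y)>-1$.

By \eqref{eq:match}, the function $\partial_xu(t_0)$ is uniformly continuous. Therefore $u(t_0,x,y)/U(x)\to f(t_0,y)$ as $x\to x_*$, uniformly in $y$. Condition (a) thus holds at time $t_0$, at any $x\ne x_*$ close to $x_*$. \qed

\section{Properties of the vorticity}
\label{sec:omega}

In this section we prove Lemma~\ref{lem:omega}. For $0<z\le1/3$ let $\Phi(z)=z\sqrt{\log(1/z)}$. With $m=\log(1/z)\ge1$ we have
\[
\Phi'=m^{1/2}-\tfrac12m^{-1/2},\qquad\Phi''=-\frac1z\bigl(\tfrac12m^{-1/2}+\tfrac14m^{-3/2}\bigr).
\]
Hence $\Phi$ is increasing and concave, $\Phi(0^+)=0$, $\Phi<1/2$, and
\begin{equation}
z\Phi'\le\Phi,\qquad\Phi\Phi'\ge z/2,\qquad-\Phi''\Phi^2\ge\Phi/2 .
\label{eq:Phi}
\end{equation}
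Choose $\eps\in(0,\delta]$ so that $4\Phi(3\eps)\le\delta^2$, and write
\[
V=V_\eps,\qquad z=V-u .
\]
For $t\ge t_0$ we have $0<\min_\TT(V_\eps-V_{\eps/2})\le z\le2V$. Also $V\le\sqrt2/10$, so that $2V(V+1)<1/3$. All arguments of $\Phi$ below therefore lie in $(0,1/3]$. Finally, $|V'|\le1$, and \eqref{eq:omega} gives
\begin{equation}
Lz=uV'-VV'=-V'z .
\label{eq:Lz}
\end{equation}

\begin{proof}[Proof of \eqref{eq:om0} and \eqref{eq:om1}]
We claim that for $t_0<t<T$,
\begin{equation}
\omega<W:=N(t)\Phi(z),\qquad N(t)=2+2(t-t_0)^{-1/2}.
\label{eq:crude}
\end{equation}
The inequality holds for $t$ close to $t_0$. By \eqref{eq:match} it also holds for large $y$, uniformly on compact time intervals. If it fails, there is thus a first time at which $\omega=W$ at some point.

Suppose that this point is on the wall. Then $\partial_y(\omega-W)\le0$ there. However, $z=V$ on the wall, so \eqref{eq:omega} and \eqref{eq:Phi} give
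\[
\partial_y(\omega-W)=-VV'+N^2\Phi(V)\Phi'(V)\ge-V+2V>0 .
\]
Suppose instead that $y>0$. Then $L(\omega-W)\ge0$, that is, $LW\le0$. However, by \eqref{eq:Phi}, \eqref{eq:Lz}, and $\omega=N\Phi(z)$,
\[
LW=N'\Phi-NV'z\Phi'-N\Phi''\omega^2\ge\bigl(N'-N+\tfrac12N^3\bigr)\Phi>0,
\]
because $N^3/4>N$ and $N^3/4>(t-t_0)^{-3/2}=-N'$. This proves \eqref{eq:crude}.

The reflection \eqref{eq:reflect} changes the sign of $\omega$ and preserves the hypotheses used so far. We conclude that
\begin{equation}
|\omega|\le N(t)\Phi(2V),
\label{eq:crude2}
\end{equation}
which implies \eqref{eq:om0}. On $[x_0,x_\delta]$ we have $\eps\le\delta\le U$, and thus $V\le\sqrt2\,U$. For $t\ge t_0+1$ it follows that $|\omega|\le4\Phi(3U)\le12U\Lambda$ there.
\end{proof}

\begin{proof}[Proof of \eqref{eq:om2}]
We work in the region where $s:=t-t_0-1\ge0$ and $x_1\le x\le x_+(\eps^2)$. There $N\le4$, and by \eqref{eq:x01} we have $V'\le-\lambda$ for some $\lambda=\lambda(\delta)>0$. Let
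\[
Z=(V+e^{-\lambda s})z,\qquad h=\omega-K\Phi(Z)-4\Phi(3\eps),\qquad K=4/\sqrt{e_*}.
\]
By \eqref{eq:Lz},
\[
LZ=-V'z^2+(-\lambda-V')e^{-\lambda s}z\ge0 .
\]
Since $\Phi$ is increasing and concave, it follows that $Lh\le0$.

We check that $h\le0$ on the initial and lateral boundaries. At $s=0$ this follows from \eqref{eq:crude}, since $Z\ge z$ and $K\ge4$. At $x=x_1$ we have $Z\ge\sqrt{e_*}\,z$, so $K\Phi(Z)\ge4\Phi(z)$ by concavity, and \eqref{eq:crude} applies again. At $x=x_+(\eps^2)$ we have $2V\le3\eps$, and we use \eqref{eq:crude2}. Moreover, $h<0$ for large $y$.

If $h>0$ somewhere at a time $t'<T$, then $e^{-t}h$ attains a positive maximum over $t\le t'$, away from these boundaries. It is not attained where $y>0$, since $L(e^{-t}h)<0$ wherever $h>0$. It is not attained on the wall either, since there $h>0$ implies $\omega>0$, and then
\[
\partial_yh=-UU'+K\Phi'(Z)(V+e^{-\lambda s})\,\omega>0 .
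\]
Hence $h\le0$.

Now choose $S_\delta\ge1$ with $e^{-\lambda(S_\delta-1)}\le\delta$. For $t\ge t_0+S_\delta$ and $x\in[x_1,x_\delta]$ we have $Z\le2V(V+\delta)\le7U^2$. Therefore
\[
\omega\le K\Phi(7U^2)+\delta^2\le(10K+1)U^2\Lambda ,
\]
and $K$ does not depend on $\delta$.
\end{proof}

\section{Construction of the weight function}
\label{sec:w}

In this section we prove Lemma~\ref{lem:w}. Fix a smooth non-increasing function $\chi$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. Fix also a smooth non-decreasing function $\beta:\RR\to[0,1/4]$ such that $\beta'>0$ on $[-3/4,3/4]$ and $\beta'=0$ outside $(-7/8,7/8)$. Writing $\eta=c/U(x)$, we define
\[
w=\chi(\phi_1)\chi(\phi_2)\chi(\phi_3)\chi(\phi_4),
\]
where
\[
\phi_1=\frac{4(c+\delta)}U,\qquad\phi_2=\frac{10E}{e_*},\qquad\phi_3=\frac{2\delta}U,\qquad\phi_4=\frac s{2\tau}+\beta(\eta)+\alpha x .
\]
The numbers $0<\alpha\le1/(4\ell)$ and $\tau>0$ are chosen below.

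The function $w$ and all its derivatives vanish unless $(x,c)$ belongs to
\[
\Sigma=\{(x,c)\in[x_0,\ell)\times\RR:\ \phi_1,\phi_2,\phi_3\le2\}.
\]
On $\Sigma$ we have $U\ge\delta$, $c\le U/2-\delta$, and $E\le e_*/5$. If in addition $x\le x_1$, then $E\le U^2/5$ by \eqref{eq:x01}, so that $\eta^2\ge4/5>(7/8)^2$. As $\eta<1/2$, this forces $\eta<-7/8$. Consequently,
\begin{equation}
(x,c)\in\Sigma\ \text{ and }\ \eta\ge-7/8\quad\Longrightarrow\quad x\in(x_1,x_\delta]\ \text{ and }\ U'(x)<0 .
\label{eq:rear}
\end{equation}
Property (w1) follows from these observations and from $\phi_4\ge s/(2\tau)$.

\subsection{Condition (w2)}
Since $\chi'\le0$, it suffices to show for each $j$ that $D\phi_j\le0$ at those points of $\Sigma$ where $1\le\phi_j\le2$.

If $1\le\phi_1\le2$, then $\eta=\phi_1/4-\delta/U\in[-3/4,1/2]$. Thus $\eta\phi_1\le1$, and $U'<0$ by \eqref{eq:rear}. We obtain
\begin{equation}
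D\phi_1=U'(4-\eta\phi_1)\le-3|U'| .
\label{eq:Dphi1}
\end{equation}
Next, $D\phi_2=0$. If $\phi_3\ge1$, then $U\le2\delta<\sqrt{e_*}$. Hence $U'<0$ and $c\le U/2-\delta\le0$, so that $D\phi_3=-2\delta cU'/U^2\le0$.

Lastly, $D\eta=U'(1-\eta^2)$, and so
\[
D\phi_4=\frac1{2\tau}+\beta'(\eta)U'(1-\eta^2)+\alpha c .
\]
By \eqref{eq:rear}, the middle term is non-positive on $\Sigma$. On the compact set $\Sigma\cap\{\eta\ge-3/4\}$ it is negative, and hence at most $-\mu$ for some $\mu=\mu(\delta)>0$. We choose
\[
\alpha=\min\Bigl\{\mu,\frac1{4\ell}\Bigr\},\qquad\tau=\frac1{\alpha\delta}.
\]
At points of $\Sigma$ with $\eta\ge-3/4$ we then have $D\phi_4\le\alpha\delta/2-\mu+\alpha/2\le0$. At the remaining points $c\le-3\delta/4$, and $D\phi_4\le\alpha\delta/2-3\alpha\delta/4<0$.

\subsection{Condition (w3)}
Let $s\le\tau$ and $x\in J_\delta$, so that $4\delta\le U\le\sqrt{e_*/10}$. Then $\phi_2,\phi_3,\phi_4\le1$ for every $c$. The corresponding factors of $w$ equal $1$, and their derivatives vanish. At $c=0$ we also have $\phi_1\le1$, whence $w=1$. Moreover $\partial_cw=4\chi'(\phi_1)/U\le0$, and \eqref{eq:Dphi1} gives
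\[
Dw\ge3|U'|\,|\chi'(\phi_1)|=\tfrac34U|U'|\,|\partial_cw| .
\]

\subsection{Condition (w4)}
We have
\[
\partial_c\phi_1=\frac4U,\qquad\partial_c\phi_2=-\frac{20c}{e_*},\qquad\partial_c\phi_3=0,\qquad\partial_c\phi_4=\frac{\beta'(\eta)}U .
\]
None of these expressions involves $\delta$, $\alpha$, or $\tau$. Also $|c|\le U\le1$ wherever $\phi_2\ge1$. Therefore $|\partial_c^n\chi(\phi_j)|\le CU^{-n}$ for $n=1,2$ and all $j$, and the bound in (w4) follows from the product rule.

If $\partial_cw$ or $\partial_{cc}w$ is nonzero, then $(x,c)\in\Sigma$, so $E\le e_*$. In addition, one of $\phi_1\ge1$, $|\eta|\le7/8$, or $\phi_2\ge1$ holds. In the first two cases $|\eta|\le7/8$, so $E\ge\frac{15}{64}U^2\ge\delta^2/5$. In the third, $E\ge e_*/10\ge\delta^2/5$. This completes the proof of Lemma~\ref{lem:w}. \qed

\end{document}
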